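\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\im}{{\rm i}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sD}{\mathsf D}
\newcommand{\Op}{{\rm Op}^{W}}
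\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Polynomial growth of Sobolev norms for the Schr\"odinger equation on generic manifolds with an elliptic closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $\langle t\rangle^\varepsilon$ bound on Sobolev norms, which holds for time dependent Schr\"odinger equations on flat tori, fails for a generic smooth metric with an elliptic closed geodesic, and in particular for a generic metric close to a flat one. For these metrics, in every dimension $d\geq2$, a generic smooth potential decaying in time produces polynomial growth along a sequence of times.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $d\geq 2$. We study the equation
\begin{equation}\label{schro}
\im\partial_t\psi=\big(-\Delta_g+V(t,x)\big)\psi\,,\qquad \psi\in L^2(M)\,,
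\end{equation}
where $V$ is real and bounded together with all its derivatives. On a flat torus its solutions satisfy
\begin{equation}\label{teps}
\|\psi(t)\|_{H^\sigma}\leq C_{\sigma,\varepsilon}\langle t\rangle^{\varepsilon}\|\psi(0)\|_{H^\sigma}\qquad\forall \sigma,\varepsilon>0\,.
\end{equation}
We prove that \emph{\eqref{teps} is false for a generic metric with an elliptic closed geodesic}. For such a metric there are smooth solutions whose $H^\sigma$ norms exceed $t^{c\sigma}$ along a sequence of times, with $c>0$ depending only on $d$. The result covers generic metrics in a whole neighborhood of the flat metrics on $\T^d$. On $\T^2$ and $\mathbb S^2$ it covers generic metrics in a $C^2$ open and dense set. We know of no earlier result deciding \eqref{teps} for generic metrics in an open set.

Estimate \eqref{teps} is due to Bourgain \cite{Bou}. It was extended to Zoll manifolds and some surfaces of revolution by Delort \cite{Del10}, and to all flat tori by Berti and Maspero \cite{BM}. Unbounded perturbations of any order less than two were treated on Zoll manifolds in \cite{BGMR}, and on flat tori by Bambusi, Langella and Montalto \cite{BLM}, whose paper is our starting point. Bambusi and Langella \cite{BL} then derived \eqref{teps} from a quantum Nekhoroshev theorem for steep integrable systems. In all these works the geodesic flow is integrable. For an arbitrary metric one has a polynomial upper bound \cite{MR}, and our theorem shows that a power of $t$ cannot be avoided.

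The proof has three steps. First, we perturb the metric so as to create a very degenerate closed geodesic, near which $-\Delta_g$ is conjugated to the square of a prescribed vector field, up to a bounded operator and a small remainder. The orbits of this field drift very slowly away from one closed orbit, cross a region where the drift is fast, and slow down again near another closed orbit. Second, we analyze the operators which almost commute with all the propagators generated by small potentials. We show that such an operator has almost the same expectation on a long chain of states of increasing frequency. Third, we apply this to the averaged density matrix of a random potential. Since its trace is one, it must be spread over many states, and so the solution must reach high frequencies. A Baire argument completes the proof.

The main point is the second step. In the slow regions, potentials which are smooth in time act irreducibly on the states with a given longitudinal quantum number $n$. In the fast region, a potential couples $n$ to $n+1$ with an amplitude which is only polynomially small. We need to follow a wave packet through \emph{one} passage only. Nothing has to be known about the rest of the geodesic flow, although the solution we construct may spend most of its time there.

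We finish with some related work and the origin of the tools. Acceleration along orbits connecting closed geodesics is the mechanism of Mather's theorem in classical mechanics \cite{BT,DLS}. Our perturbations of the metric use the method of Klingenberg and Takens \cite{KT,CMi}. Periodic orbits which are degenerate to arbitrary order were constructed for area preserving maps in \cite{GTS,GT} and for billiards in \cite{Cal}. The normal form is of the kind introduced in \cite{Wei,Gui,Zel}. Averaged density matrices were used in the study of Markovian potentials by Pillet \cite{Pil}, and growth for random potentials which are not uniformly smooth in time is proved in \cite{Bou,EKS,Ner}. With smooth time dependence, logarithmic growth on tori goes back to \cite{Bou2}. Polynomial growth is known for perturbations of operators with constant spectral gaps, such as the harmonic oscillator \cite{Del14,Mas}.

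\section{Main result}

All operators act on half-densities, so that $L^2(M)$ does not depend on $g$. For a fixed metric this amounts to identifying $\psi$ with $\psi\,|d{\rm vol}_g|^{1/2}$. We fix a reference metric $\bar g$ and put $\|\psi\|_\sigma=\|(1-\Delta_{\bar g})^{\sigma/2}\psi\|$, where $\|\cdot\|$ is the $L^2$ norm. Scalar products are antilinear in the first argument. The propagator of \eqref{schro} is denoted by $\cU_{g,V}(t,t')$. The set of smooth metrics carries the $C^\infty$ topology, unless another one is specified.

\begin{definition}
We denote by $\cE$ the set of metrics having a closed geodesic whose linearized Poincar\'e map has $2(d-1)$ distinct eigenvalues, all of modulus one. Its closure is denoted by $\overline\cE$.
\end{definition}

The set $\cE$ is open, because simple eigenvalues of a symplectic matrix cannot leave the unit circle. It is nonempty on every $M$ (see the end of Appendix \ref{app.geo}).

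\begin{definition}
We denote by $\cV$ the Fr\'echet space of real functions $V\in C^\infty(\R\times M)$ which tend to zero as $|t|\to\infty$, uniformly in $x$, together with all their derivatives. Its seminorms are the $C^k(\R\times M)$ norms.
\end{definition}

Recall that a set is \emph{residual} if it contains a countable intersection of open dense sets.

\begin{theorem}\label{main}
Let $M$ be a closed manifold of dimension $d\geq2$, and let
$$c_d=\frac1{4(d+1)(d+5)}\,.$$
For every $g$ in a residual subset of $\overline\cE$ the following holds. For every $(V,\psi)$ in a residual subset of $\cV\times C^\infty(M)$ there is a sequence $t_j\to+\infty$ such that
\begin{equation}\label{growth}
\lim_{j\to\infty}t_j^{-c_d\sigma}\,\|\cU_{g,V}(t_j,0)\psi\|_\sigma=+\infty\qquad\forall\sigma>0\,.
\end{equation}
\end{theorem}

In particular $V$ can be taken arbitrarily small in any $C^k$ norm. The main examples are the following.

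\begin{corollary}\label{cor}
\begin{enumerate}
\item The flat metrics on $\T^d$, $d\geq 2$, have an open neighborhood in which the conclusion of Theorem \ref{main} holds for a residual set of metrics.
\item On any closed surface there is a $C^2$ open and dense set of metrics in which a $C^\infty$ generic metric either has an Anosov geodesic flow or satisfies the conclusion of Theorem \ref{main}. On $\mathbb S^2$ and $\T^2$ only the second case occurs.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not expect $c_d$ to be optimal. The theorem says nothing about metrics with an Anosov geodesic flow.
\end{remark}

Theorem \ref{main} is proved in Sections \ref{sec.nf}--\ref{sec.growth}, and Corollary \ref{cor} in Appendix \ref{app.geo}.

\section{Normal form}\label{sec.nf}

\subsection{Statement of the normal form theorem}

Let $\nu=d-1$ and $Y=(\R/2\pi\Z)\times\R^\nu$. We use coordinates $(\tau,x)$ on $Y$, with $x=(x_1,x')$, and dual variables $(\lambda,\xi)$. When $d=2$ the variable $x'$ is absent. Put
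$$z=(x,\xi/\lambda)\,,\qquad \gamma_0=\{z=0,\ \lambda>0\}\subset T^*Y\,,\qquad D=-\im\partial\,.$$
We write $L^2_\alpha(Y)$ for the $L^2$ space defined by $u(\tau+2\pi,x)=e^{2\pi\im\alpha}u(\tau,x)$, and $\pi_M$ for the projection $T^*M\to M$. Given an integer $r\geq2$ and $\rho\geq0$, define
\begin{equation}\label{aL}
a(x_1)=\rho\,x_1^r(\rho-x_1)^r\,,\qquad L=D_\tau+\tfrac12\big(aD_{x_1}+D_{x_1}a\big)\,.
\end{equation}

\begin{theorem}\label{nf}
Let $\cO\subset\cE$ be open and nonempty, and let $r,N\geq2$ be integers. After multiplying all the metrics of $\cO$ by the same constant, one can find a smooth family $g_\rho\in\cO$, $0\leq\rho\leq\rho_0$, a number $\alpha$, and classical Fourier integral operators $F=F_\rho:L^2_\alpha(Y)\to L^2(M)$ of order zero, associated with a smooth family of homogeneous canonical transformations $\chi_\rho$, with the following properties. The first two hold microlocally in a fixed conic neighborhood of $\gamma_0$, uniformly in $\rho$.
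\begin{enumerate}
\item $F$ is microlocally unitary.
\item One has
\begin{equation}\label{nfeq}
F^*(-\Delta_{g_\rho})F=L^2+B+E\,.
\end{equation}
Here $B$ and $E$ are classical pseudodifferential operators of orders $0$ and $2$. The Weyl symbol of $B$ does not depend on $\tau$. The homogeneous components of degree greater than $-N$ of the Weyl symbol of $E$ are $O(|z|^N)$ on $\{\lambda=1\}$.
\item There are real functions $W_\beta\in C^\infty(M)$, indexed by the multi-indices of length $|\beta|<N$ in $2\nu$ variables, such that
$$\frac1{2\pi}\int_0^{2\pi}W_\beta\big(\pi_M\chi_0(\tau,x,1,\xi)\big)\,d\tau=z^\beta+O(|z|^N)\,.$$
\item The map $\Phi_\rho(\tau,x)=\pi_M\chi_\rho(\tau,x,1,0)$ is a local diffeomorphism at $(0,0)$, and $\Phi_0(\tau,0)\neq\Phi_0(0,0)$ for $\tau\notin2\pi\Z$.
\end{enumerate}
\end{theorem}

We shall also use Egorov's theorem in the following standard form, which follows from the calculus of \cite{Hor}.

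\begin{theorem}[Egorov]\label{egorov}
Let $0\leq\delta<1/2$, and let $A$ be an operator on $M$ whose symbol $b$ ranges in a bounded subset of $S^0_{1-\delta,\delta}$. Near $\gamma_0$, the symbol of $F^*AF$ ranges in a bounded subset of the same class. It equals $b\circ\chi_\rho$ modulo symbols of order $2\delta-1$, and all the terms of its asymptotic expansion are supported in the support of $b\circ\chi_\rho$. If $A$ is classical, so is $F^*AF$.
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{nf}}

Near an elliptic closed geodesic, a small perturbation creates a longer closed geodesic whose Poincar\'e map is a linear shear up to high order. A shear is a limit of rational rotations. Repeating the construction near such a rotation, we obtain a closed geodesic whose Poincar\'e map is the identity up to $O(|z|^N)$. This gives $g_0$. We then choose $g_\rho$ so that the Poincar\'e map has the same jet as the time $2\pi$ map of the Hamiltonian $a(x_1)\xi_1$. Quantizing the resulting conjugacy and averaging in $\tau$ yields \eqref{nfeq}. There is no additional term of order one, because the subprincipal symbol of the Laplacian vanishes. The full proof is in Appendices \ref{app.geo} and \ref{app.nf}.

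\section{Analysis of the normal form dynamics}\label{sec.an}

Fix a nonempty open set $\cO\subset\cE$, an integer $k\geq1$ and $\theta\in(0,1)$. For a large parameter $\Lambda$ we set
\begin{equation}\label{par}
r=10(k+1)\,,\qquad\delta=\frac1r\,,\qquad\rho=\Lambda^{-\theta\delta/(2r+1)}\,,\qquad\eta=\Lambda^{-d-4}\,.
\end{equation}
Choose $N$, independent of $\Lambda$, so that $\Lambda^2\rho^N\leq\eta$. Apply Theorem \ref{nf} and put $H_0=-\Delta_{g_\rho}$. The letter $n$ always denotes an element of $(\Z+\alpha)\cap[\Lambda^\theta,\Lambda]$. Thus $\rho^{2r+1}\geq n^{-\delta}$, and a sufficiently high fixed power of $1/n$ is smaller than $\eta$. Implicit constants never depend on $\Lambda$ or $n$. Errors are measured in $L^2$ or in operator norm. For a potential $V$ supported in $0<t<1$ we define
$$\cM(V)=\int e^{\im tH_0}V(t)e^{-\im tH_0}\,dt\,.$$
The aim of this section is the following result.

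\begin{proposition}\label{chain}
There are times $T_n\in(0,1)$, a family $\cW$ of $O(\Lambda)$ real potentials $V\in C_c^\infty((0,1)\times M)$, and smooth vectors $\psi_n$, with
\begin{gather*}
\|V\|_{C^k}\lesssim\Lambda\,,\qquad\int\|V(t)\|_{L^\infty}dt\lesssim1\,,\\
\langle\psi_n,\psi_m\rangle=\delta_{nm}+O(\eta)\,,\qquad\|\psi_n\|_k\lesssim n^k\,,
\end{gather*}
which have the following property. Let $\Gamma$ be self-adjoint, with $\|\Gamma\|\leq1$ and
\begin{equation}\label{comm}
[\Gamma,\cM(V)]=O(\eta)\quad\forall V\in\cW\,,\qquad[\Gamma,e^{-\im T_nH_0}]=O(\eta)\quad\forall n\,.
\end{equation}
Then $\langle\psi_{n+1},\Gamma\psi_{n+1}\rangle-\langle\psi_n,\Gamma\psi_n\rangle=O(\Lambda^{-2})$ for all $n\leq\Lambda-1$.
\end{proposition}

\subsection{Wave packets}

Fix $n$. Define $a_0$, $\ell\in(0,\rho/2)$, $S$ and $T=T_n$ by
$$a(\ell)=a_0=n^{5\delta-1}\,,\qquad S=\int_\ell^{\rho/2}\frac{dy}{a(y)}\,,\qquad T=\frac Sn\,.$$
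Since $a(\ell)\leq\ell^r$ and $a(\rho/2)\gtrsim n^{-\delta}$, we have
\begin{equation}\label{scales}
n^{-\delta}\leq\ell=o(\rho)\,,\qquad S\asymp\ell/a_0\,,\qquad n^{-6\delta}\lesssim T\lesssim n^{-5\delta}\,.
\end{equation}
On the region $\cD=\{\ell/2\leq x_1\leq\rho-\ell/2,\ |x'|\leq\ell\}$, where $a\gtrsim a_0$, we use the coordinates
$$s_1=\int_{\rho/2}^{x_1}\frac{dy}{a(y)}\,,\qquad s'=\frac{x'}{a_0}\,.$$
The points $x^-=(\ell,0)$ and $x^+=(\rho-\ell,0)$ correspond to $s=(-S,0)$ and $s=(S,0)$. On half-densities written in these coordinates,
\begin{equation}\label{coord}
L=D_\tau+D_{s_1}\,,\qquad D_{x_1}=\frac1a\Big(D_{s_1}+\frac\im2a'\Big)\,,\qquad D_{x'}=\frac1{a_0}D_{s'}\,.
\end{equation}
We put $L_n=L-n$ and $\sD=(D_\tau-n,D_s)$.

\begin{definition}
Let $\Omega$ be $n^\delta$ or $n^{2\delta}$. A family of half-densities $u$ belongs to $\cA(\Omega)$ if it is supported in $x\in\cD$ and $\|\sD^\beta u\|\leq C_\beta\Omega^{|\beta|}$ for all $\beta$. It belongs to $\cA^\pm$ if it is in $\cA(n^\delta)$ and is supported in $|s-(\pm S,0)|\lesssim n^{-2\delta}S$.

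An operator is \emph{tame} if it is a finite sum of terms $c(\tau,s)\,\Omega^{-|\beta|}\sD^\beta$ with $|\partial^{\beta'}c|\leq C_{\beta'}\Omega^{|\beta'|}$ for all $\beta'$.
\end{definition}

Tame operators form an algebra, preserve $\cA(\Omega)$ and do not enlarge supports. By \eqref{coord} and $\partial_{s_1}=a\partial_{x_1}$, the operators $a_0\Omega^{-1}D_{x_j}$ are tame on $\cD$. Hence
\begin{equation}\label{freq}
\|(D_\tau-n,D_x)^\beta u\|\lesssim n^{(1-3\delta)|\beta|}\leq(n\rho)^{|\beta|}\qquad\forall u\in\cA(\Omega)\,.
\end{equation}
In particular, up to $O(n^{-\infty})$, such a $u$ is microlocalized at frequency $n$ in the cone where Theorem \ref{nf} applies.

\begin{lemma}\label{taylor}
Let $u\in\cA(\Omega)$, and let $A$ have a left symbol $b$ in a bounded subset of $S^0_{1-\delta,\delta}$. For a large fixed $N'$ one has $Au=A_nu+O(\eta)$, where
$$A_n=\sum_{|\beta|<N'}\frac1{\beta!}\,\partial^\beta_{\lambda,\xi}b(\tau,x,n,0)\,(D_\tau-n,D_x)^\beta\,.$$
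The term of index $\beta$ is $n^{-2\delta|\beta|}$ times a tame operator. Furthermore $Eu=O(\eta)$.
\end{lemma}

\begin{proof}
By \eqref{freq} we may cut off $b$ to $|(\lambda-n,\xi)|\leq n/2$ and apply Taylor's formula at $(n,0)$. The coefficient of index $\beta$ is $O(n^{(\delta-1)|\beta|})$, and each derivative in $(\tau,x)$ costs $n^\delta$. Since $\Omega/a_0\leq n^{1-3\delta}$, the terms have the stated form. The remainder is $O(n^{C-2\delta N'})$, with $C$ independent of $N'$.

For the left symbol $e$ of $E$, Item 2 of Theorem \ref{nf} gives
$$\partial^\beta_{\lambda,\xi}e(\tau,x,n,0)=O\big(n^{2-|\beta|}\rho^{N-|\beta|}\big)\qquad\text{on }\cD\,.$$
Indeed $|x|\lesssim\rho$, and the $j$-th term in the passage from the Weyl symbol to the left symbol carries a factor at most $(n\rho^2)^{-j}\leq1$. The same expansion and \eqref{freq} now give $Eu=O(n^2\rho^N)=O(\eta)$.
\end{proof}

If $u=e^{\im n\tau}f$, then $e^{-2\im ntL_n}$ translates $f$ by $2nt$ in both $\tau$ and $s_1$. At time $T$ it maps $\cA^-$ to $\cA^+$.

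\begin{lemma}\label{flow}
Let $u\in\cA(\Omega)$ and $|t|\leq T$. Assume that $e^{-2\im nt'L_n}u$ is supported in $\cD$ for all $t'$ between $0$ and $t$. Then
$$e^{-\im tH_0}Fu=FU(t)u+O(\eta)\,,\qquad U(t)=e^{-\im n^2t}e^{-2\im ntL_n}Z(t)\,.$$
Here $Z(t)$ is a differential operator commuting with $D_\tau$, $Z(0)=1$, and $Z(t)$ and $\Omega^{-2}\partial_tZ(t)$ are tame on the support of $u$.
\end{lemma}

\begin{proof}
We have $L^2=n^2+2nL_n+L_n^2$. With $B_n$ given by Lemma \ref{taylor}, put
$$R(t)=e^{2\im ntL_n}(L_n^2+B_n)e^{-2\im ntL_n}\,.$$
This operator commutes with $D_\tau$, and it is $\Omega^2$ times a tame operator on the support of $u$. Let $Z(t)$ be the Dyson series for $\im\partial_tZ=R(t)Z$, truncated at a large fixed order. Each order gains a factor $T\Omega^2\lesssim n^{-\delta}$. By \eqref{nfeq} and Lemma \ref{taylor} we get $(\im\partial_t-H_0)FU(t)u=O(\eta)$. Duhamel's formula concludes the proof.
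\end{proof}

\subsection{The slow regions}

Fix a real $\varphi\in C_c^\infty(0,1)$ with $\int\varphi=1$ and $\int t^j\varphi(t)\,dt=0$ for $1\leq j\leq (d+4)/(\theta\delta)$. Put $\varphi_n(t)=n^{7\delta}\varphi(n^{7\delta}t)$.

\begin{lemma}\label{average}
Let $W\in C^\infty(M)$ be fixed, and let $\bar w$ be the average in $\tau$ of the Weyl symbol of $A=F^*WF$. If $u\in\cA(n^{2\delta})$ is supported in $|x-x^\pm|\leq\ell/4$, then
$$\cM(\varphi_nW)Fu=F\,\Op(\bar w)u+O(\eta)\,.$$
\end{lemma}

\begin{proof}
For $0\leq t\leq n^{-7\delta}$ we have $2nt=o(S)$, so the translates of $u$ remain in $|x-x^\pm|\leq\ell/2$. By Lemmas \ref{taylor} and \ref{flow},
$$e^{\im tH_0}We^{-\im tH_0}Fu=FU(-t)A_nU(t)u+O(\eta)\,.$$
Moreover
$$U(-t)A_nU(t)=\big[e^{2\im ntL_n}Z(-t)e^{-2\im ntL_n}\big]\big[e^{2\im ntL_n}A_ne^{-2\im ntL_n}\big]Z(t)\,.$$
The conjugations translate the coefficients by $2nt$ in $\tau$ and $s_1$, and only the coefficients of $A_n$ depend on $\tau$. Expanding these in Fourier series we obtain
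$$U(-t)A_nU(t)u=\sum_{j\in\Z}e^{2\im njt}v_j(t)\,,\qquad v_0(0)=\Op(\bar w)u+O(\eta)\,.$$
All the coefficients involved are built from $a_0/a$ and from functions of $x$ with bounded derivatives. In the region considered, each derivative $\partial_{s_1}=a\partial_{x_1}$ of such a coefficient gains a factor $a_0/\ell$. Thus each time derivative of $v_j$ costs at most $O(na_0/\ell+n^{4\delta})=O(n^{6\delta})$. Since the symbol of $A$ is uniformly smooth in $\tau$,
$$\|\partial_t^pv_j(t)\|\leq C_p\,n^{6\delta p}\langle j\rangle^{-2}\qquad\forall p\geq0\,.$$
Now integrate against $\varphi_n$. For $j\neq0$ each integration by parts gains $n^{7\delta-1}$. For $j=0$, Taylor's formula and the vanishing moments of $\varphi$ give $v_0(0)+O(\eta)$.
\end{proof}

We include all the potentials $\varphi_nW_\beta$ in $\cW$. Their $C^k$ norms are $O(n^{7\delta(k+1)})=O(\Lambda)$. Given $\Gamma$ as in Proposition \ref{chain}, consider the bounded Hermitian form
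$$Q(u,v)=\langle Fu,\Gamma Fv\rangle\,.$$
The next statement is a quantitative form of Schur's lemma.

\begin{lemma}\label{schur}
For each sign $\pm$ and each $m_0\in\{n,n+1\}$ there is a real number $p^\pm_{m_0}=O(1)$ such that
$$Q(u,v)=p^\pm_{m_0}\langle u,v\rangle+O(n^{d+1}\eta)$$
whenever $u,v\in\cA^\pm$ and $D_\tau u=m_0u$.
\end{lemma}

\begin{proof}
\emph{Step 1: Hermite functions.} Put $J=\lfloor n^\delta\ell/a_0\rfloor$ and $\kappa^2=n^{-3\delta}\ell a_0$. Then $J+1\leq n$, $n^{-1}\leq\kappa\leq1$, and
\begin{equation}\label{herm}
\kappa\sqrt J\asymp n^{-\delta}\ell\,,\qquad\sqrt J/\kappa\asymp n^{2\delta}/a_0\,.
\end{equation}
Let $b_j=\big(\kappa^{-1}(x_j-x_j^\pm)+\im\kappa D_{x_j}\big)/\sqrt2$, and let $h_\beta$ be the associated Hermite functions, normalized in $L^2(Y)$. For $m\in\Z+\alpha$ with $|m-n|\leq n^{2\delta}$ let
$$\cS_m(J)=\operatorname{span}\{e^{\im m\tau}h_\beta\,:\ |\beta|\leq J\}\,.$$
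On $\cS_m(2J)$ a product of $p$ operators $b_j,b_j^*$ has norm $O(J^{p/2})$. By \eqref{herm}, every unit vector of $\cS_m(2J)$ therefore satisfies the assumptions of Lemma \ref{average}, up to an error $O(n^{-\infty})$ in all weighted Sobolev norms.

Conversely, on $\cA^\pm$ each $b_j$ or $b_j^*$ costs only $O(n^{-\delta}\sqrt J)$, and $D_\tau-n$ costs $O(n^\delta)$. Hence every element of $\cA^\pm$ is within $O(n^{-\infty})$ of $\bigoplus_m\cS_m(J)$. It is thus enough to estimate $Q$ on $\cS_{m_0}(J)\times\bigoplus_m\cS_m(J)$.

\emph{Step 2: position and momentum.} For a polynomial $P(z)$ write $\widehat P=\Op(P(x,\xi/m))$. If $P$ has bounded degree and coefficients, $\widehat P$ has bounded norm on $\cS_m(2J)$ and raises $|\beta|$ by a bounded amount.

Apply Lemma \ref{average} to $W_\beta$ and replace $\bar w|_{\lambda=m}$ by its Taylor polynomial $P_{\beta,m}(z)$ of degree less than $N$. The remainder contributes $O(\rho^N)$, by the argument used for $E$ in Lemma \ref{taylor}. Therefore
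$$\cM(\varphi_nW_\beta)F=F\widehat P_{\beta,m}+O(\eta)\qquad\text{on }\cS_m(2J)\,.$$
The symbol $\bar w$ is real and classical. Hence $P_{\beta,m}$ is real and, by Item 3 of Theorem \ref{nf},
$$P_{\beta,m}=z^\beta+O(\rho+n^{-1})\,,\qquad P_{\beta,m}-P_{\beta,m_0}=O(|m-m_0|n^{-2})\,,$$
in the sense of coefficients. So the $P_{\beta,m_0}$ form a basis of the polynomials of degree less than $N$. We can then find real linear combinations $X_j,\Xi_j$ of the operators $\cM(\varphi_nW_\beta)$, with bounded coefficients, such that on $\cS_m(2J)$
\begin{equation}\label{XXi}
X_jF=F(x_j+\widehat e_j)+O(\eta)\,,\qquad\Xi_jF=F(m^{-1}D_{x_j}+\widehat e_j{}')+O(\eta)\,.
\end{equation}
Here $e_j,e_j'$ are polynomials with coefficients $O(|m-m_0|n^{-2})$. The operators $X_j,\Xi_j$ are self-adjoint, have bounded norm, and commute with $\Gamma$ up to $O(\eta)$.

\emph{Step 3: $m=m_0$.} By \eqref{XXi}, $Q(u,b_j^*v)=Q(b_ju,v)+O(n\eta)$ for unit vectors of $\cS_{m_0}(J)$. The matrix of $Q$ in the Hermite basis therefore satisfies
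$$Q_{\beta,\beta'}=\sqrt{\beta_j/\beta'_j}\;Q_{\beta-1_j,\,\beta'-1_j}+O(n\eta)\qquad\text{if }\beta'_j\geq1\,,$$
where $1_j$ is the $j$-th unit multi-index and the first term is absent if $\beta_j=0$. Iteration gives $Q_{\beta,\beta}=Q_{0,0}+O(n^2\eta)$. If $\beta\neq\beta'$, by symmetry we may assume $\beta_j'>\beta_j$ for some $j$, and iteration in this index gives $Q_{\beta,\beta'}=O(n^2\eta)$. The dimension of $\cS_{m_0}(J)$ is at most $n^{d-1}$. This proves the estimate on $\cS_{m_0}(J)$, with $p^\pm_{m_0}=Q_{0,0}$.

\emph{Step 4: $m\neq m_0$.} The self-adjoint operator $K=\im m_0[\Xi_1,X_1]-1$ commutes with $\Gamma$ up to $O(n\eta)$. A commutator of two operators $\widehat P$ carries a factor $1/m$. So \eqref{XXi} gives
$$KF=\frac{m_0-m}m\,F(1+\widehat G)+O(n\eta)\qquad\text{on }\cS_m(2J-N)\,,$$
where $G$ is a polynomial of bounded degree with coefficients $O(1/n)$.

Let $u\in\cS_{m_0}(J)$ and $v\in\cS_m(J)$ be unit vectors. Then $KFu=O(n\eta)$. A finite Neumann series for $(1+\widehat G)^{-1}$ produces $v'$ with $\|v'\|\lesssim n$ and $KFv'=Fv+O(n^2\eta)$. Hence
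$$Q(u,v)=\langle KFu,\Gamma Fv'\rangle+O(n^2\eta)=O(n^2\eta)\,.$$
There are $O(n^{2\delta})$ values of $m$, and the lemma follows.
\end{proof}

\subsection{The fast region}

Let $f(s)$ be a fixed real bump function dilated by the factor $n^{-2\delta}S$, and normalized so that
$$u_n=e^{\im n\tau}f(s_1+S,s')\in\cA^-\,,\qquad u_n'=e^{\im(n+1)\tau-\im s_1}f(s_1-S,s')\in\cA^+$$
are unit vectors. We define $\psi_n=Fu_n$. The $u_n$ are orthonormal, so Item 1 of Theorem \ref{nf} and \eqref{freq} give the estimates on $\psi_n$ stated in Proposition \ref{chain}.

Let $\vartheta\geq0$ be a nonzero bump function on $\R$, and let $\tilde\vartheta(x')$ be a cutoff equal to one near $0$. Both have small fixed supports near the origin. Put
$$\varpi(\tau,x)=\vartheta(\tau)\,\vartheta(s_1(x_1))\,\tilde\vartheta(x')\,,\qquad W^\sharp=\varpi\circ\Phi_\rho^{-1}\,,$$
using the local inverse near $\Phi_\rho(0,0)$ and extending by zero. By Item 4 of Theorem \ref{nf}, $W^\sharp\circ\Phi_\rho=\varpi$ for all $\tau$ and all $|x|\leq2\rho$. The derivatives of order $j$ of $W^\sharp$ are $O(\rho^{-(2r+1)j})=O(\Lambda^{\theta\delta j})$.

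Fix a real $\zeta\in C_c^\infty(0,1)$ equal to one on $[1/4,3/4]$. We complete $\cW$ by adding the potentials $V^\sharp_n=\zeta(t/T_n)W^\sharp$, whose $C^k$ norms are $O(n^{6\delta k})=O(\Lambda)$.

\begin{lemma}\label{coupling}
Let $A^\sharp=e^{-\im TH_0}\cM(V_n^\sharp)$. There are $v^\pm\in\cA^\pm$ such that
\begin{equation}\label{Asharp}
A^\sharp Fu_n=Fv^++O(\eta)\,,\qquad(A^\sharp)^*Fu_n'=Fv^-+O(\eta)\,.
\end{equation}
Furthermore $|\langle Fu_n',A^\sharp Fu_n\rangle|\gtrsim1/n$.
\end{lemma}

\begin{proof}
After a cutoff to frequencies $\gtrsim\Lambda^\theta$, which is harmless on our states, $W^\sharp$ ranges in a bounded subset of $S^0_{1,\delta}$. Theorem \ref{egorov} and Lemma \ref{taylor} give
$$W^\sharp Fu=F(\varpi+n^{-\delta}C)u+O(\eta)\qquad\forall u\in\cA(n^\delta)\,,$$
where $C$ is tame with coefficients supported in $|s_1|\leq1$. By Lemma \ref{flow}, the first identity of \eqref{Asharp} holds with
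$$v^+=\int\zeta(t/T)\,U(T-t)(\varpi+n^{-\delta}C)U(t)u_n\,dt\,.$$
The total translation in $s_1$ is $2nT=2S$ for every $t$, so $v^+\in\cA^+$. The second identity is proved in the same way, backward in time. We also have
\begin{equation}\label{melnikov}
\langle Fu_n',A^\sharp Fu_n\rangle=\int\zeta(t/T)\big\langle U(t-T)u_n',(\varpi+n^{-\delta}C)U(t)u_n\big\rangle dt+O(\eta)\,.
\end{equation}

First replace $Z$ by $1$ and drop $C$. The function $e^{\im(\tau-s_1)}$ is invariant under the translations, and $\zeta(t/T)=1$ whenever the packet meets $|s_1|\leq1$. Up to a constant phase we obtain
$$\int\vartheta(\tau)\vartheta(s_1)e^{-\im(\tau-s_1)}f(s_1+S-2nt,s')^2\,dt\,d\tau\,ds=\frac1{4\pi n}\Big|\int\vartheta(\tau)e^{-\im\tau}d\tau\Big|^2\,.$$
This is a positive constant times $1/n$.

To bound the other terms, note that each point spends a time at most $1/n$ in $|s_1|\leq1$. For any family $v(t)$, bounding $|v(t)|$ pointwise by $|v(0)|+\int_0^T|\partial_tv|$, we get
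$$\int_0^T\big\|\mathbf 1_{|s_1|\leq1}e^{-2\im ntL_n}v(t)\big\|^2dt\leq\frac1n\Big(\|v(0)\|+\int_0^T\|\partial_tv\|dt\Big)^2\,.$$
For $v=n^{-\delta|\beta|}\sD^\beta Z(t)u_n$ the last bracket is $O(1)$. For $v=(Z(t)-1)u_n$ it is $O(Tn^{2\delta})=O(n^{-\delta})$. The same bounds hold for $u_n'$ backward in time. By the Cauchy--Schwarz inequality, the other terms of \eqref{melnikov} are $O(n^{-1-\delta})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chain}]
In this proof $\approx$ means equality up to $O(n^{d+1}\eta)$. By Lemma \ref{schur}, $Q(u_n,u_n)\approx p^-_n$.

When $n$ is replaced by $n+1$, the numbers $a_0,\ell,S$ change by factors $1+O(1/n)$. So $u_{n+1}$ also belongs to the class $\cA^-$ defined by $n$. The vector $v=U(T)u_{n+1}$ is in $\cA^+$ and satisfies $D_\tau v=(n+1)v$ and $\|v\|=1+O(\eta)$. By \eqref{comm} and Lemmas \ref{flow} and \ref{schur},
$$Q(u_{n+1},u_{n+1})\approx Q(v,v)\approx p^+_{n+1}\,.$$

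Finally let $\mu=\langle Fu_n',A^\sharp Fu_n\rangle$. Since $[\Gamma,A^\sharp]=O(\eta)$, Lemmas \ref{schur} and \ref{coupling} give
$$p^+_{n+1}\,\mu\approx Q(u_n',v^+)\approx Q(v^-,u_n)\approx p^-_n\,\mu\,.$$
As $|\mu|\gtrsim1/n$, we conclude that $p^+_{n+1}-p^-_n=O(n^{d+2}\eta)=O(\Lambda^{-2})$.
\end{proof}

\section{Growth of Sobolev norms}\label{sec.growth}

We first construct an operator $\Gamma$ to which Proposition \ref{chain} applies. It is an Abel mean, as in the mean ergodic theorem.

\begin{lemma}\label{abel}
Let $U_1,\dots,U_{m}$ be unitary operators, let $\Gamma_0$ be the orthogonal projection on a unit vector $\phi$, and let $0<\varepsilon<1/2$. Define
$$\cT(X)=\frac1m\sum_{i=1}^mU_iXU_i^*\,,\qquad\Gamma=\varepsilon\sum_{j\geq0}(1-\varepsilon)^j\,\cT^j(\Gamma_0)\,.$$
Then $\Gamma\geq0$, $\tr\Gamma=1$, and in the Hilbert--Schmidt norm
$$\|\Gamma\|_{HS}^2\leq\langle\phi,\Gamma\phi\rangle\,,\qquad\|[\Gamma,U_i]\|_{HS}^2\leq4m\varepsilon\,.$$
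\end{lemma}

\begin{proof}
The map $\cT$ preserves positivity and trace. Take the Hilbert--Schmidt product of $\Gamma$ with the identity $\Gamma-(1-\varepsilon)\cT(\Gamma)=\varepsilon\Gamma_0$. This gives
$$\varepsilon\|\Gamma\|^2_{HS}+\frac{1-\varepsilon}{2m}\sum_i\|U_i\Gamma U_i^*-\Gamma\|_{HS}^2=\varepsilon\langle\phi,\Gamma\phi\rangle\leq\varepsilon\,,$$
and both inequalities follow.
\end{proof}

In the next statement it is essential that the exponents $4d+17$ and $1/(d+1)$ do not depend on $k$ or $\theta$.

\begin{proposition}\label{finite}
Let $\cO\subset\cE$ be open and nonempty, $k\geq1$ and $\theta\in(0,1)$. For all large $\Lambda$ there are a metric $g_\Lambda$ in a fixed compact subset of $\cO$, a time $t_\Lambda\asymp\Lambda^{4d+17}$, a real $V_\Lambda\in C_c^\infty((0,t_\Lambda)\times M)$ and $\phi_\Lambda\in C^\infty(M)$ such that
$$\|V_\Lambda\|_{C^k}\lesssim\Lambda^{-1}\,,\qquad\|\phi_\Lambda\|_k\lesssim\Lambda^{\theta k}\,,\qquad\|\cU_{g_\Lambda,V_\Lambda}(t_\Lambda,0)\phi_\Lambda\|_\sigma\gtrsim\Lambda^{\sigma/(d+1)}$$
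for every fixed $\sigma>0$.
\end{proposition}

\begin{proof}
Multiplying the metric by a constant amounts to rescaling $t$ and $V$, which does not affect the statement. So we may use the setting of Section \ref{sec.an}, taking for $g_\Lambda$ the metric $g_\rho$.

Let $n_0$ be the smallest value of $n$, and let $\phi_\Lambda=\psi_{n_0}/\|\psi_{n_0}\|$. Apply Lemma \ref{abel} with $\phi=\phi_\Lambda$, with $\varepsilon=\eta^4/\Lambda=\Lambda^{-4d-17}$, and with the $O(\Lambda)$ unitary operators
\begin{equation}\label{gen}
e^{-\im H_0}\,,\qquad e^{-\im T_nH_0}\,,\qquad\cU_{g_\rho,\eta V}(1,0)\quad(V\in\cW)\,.
\end{equation}
Each of them commutes with $\Gamma$ up to $O(\eta^2)$. By Duhamel's formula,
$$\cU_{g_\rho,\eta V}(1,0)=e^{-\im H_0}\big(1-\im\eta\,\cM(V)+O(\eta^2)\big)\,,$$
so \eqref{comm} holds.

By Proposition \ref{chain}, the numbers $\langle\psi_n,\Gamma\psi_n\rangle$ differ from one another by $O(\Lambda^{-1})$. There are at least $\Lambda/2$ of them. Their sum is at most $2\tr\Gamma=2$, because the Gram matrix of the $\psi_n$ has norm at most $2$. Hence they are all $O(\Lambda^{-1})$, and
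$$\|\Gamma\|_{HS}^2\leq\langle\phi_\Lambda,\Gamma\phi_\Lambda\rangle\lesssim\Lambda^{-1}\,.$$
Let $\Pi$ be the spectral projection of $H_0$ on $[0,\Lambda^{2/(d+1)}]$. By Weyl's bound its rank is $O(\Lambda^{d/(d+1)})$. Therefore
$$\tr(\Pi\Gamma)\leq\|\Pi\|_{HS}\|\Gamma\|_{HS}\lesssim\Lambda^{-1/(2d+2)}\,.$$

Now $\tr(\Pi\Gamma)$ is a weighted average of $\|\Pi U\phi_\Lambda\|^2$ over the finite products $U$ of the operators \eqref{gen}. The products with at most $1/\varepsilon$ factors have total weight at least $1/2$. For large $\Lambda$, one of them thus satisfies $\|\Pi U\phi_\Lambda\|^2\leq1/2$. This $U$ is the propagator, over a time at most $1/\varepsilon$, of a potential $V_\Lambda$ which is a sum of time translates of potentials $\eta V$ with disjoint supports. Hence $\|V_\Lambda\|_{C^k}\lesssim\eta\Lambda$. Take $t_\Lambda=1/\varepsilon$. The remaining free evolution commutes with $\Pi$, and the lower bound follows.
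\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $c=1/\big((d+1)(4d+18)\big)>c_d$. In the Polish space $\overline\cE\times\cV\times C^\infty(M)$ consider, for $j\geq1$, the set
$$\mathcal G_j=\big\{(g,V,\psi)\,:\ \|\cU_{g,V}(t,0)\psi\|_{1/j}>t^{c/j}\|\psi\|\ \text{ for some }t>j\big\}\,.$$
It is open, since by the usual energy estimates the solution at a fixed time depends continuously on $(g,V,\psi)$ in every Sobolev norm.

We show that it is dense. Any nonempty open set contains the product of a nonempty open set $\cO\subset\cE$, a $C^k$ ball around some $V_0\in C_c^\infty(\R\times M)$, and an $H^k$ ball around some smooth $\psi_0$, for some $k\geq 1$. Take $t_0>0$ with $V_0=0$ for $t\geq t_0$. Apply Proposition \ref{finite} with $2\theta k<c/j$, and put
$$V(t)=V_0(t)+V_\Lambda(t-t_0)\,,\qquad\psi^\pm=\psi_0\pm\Lambda^{-2\theta k}\,\cU_{g_\Lambda,V_0}(0,t_0)\phi_\Lambda\,.$$
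The metrics $g_\Lambda$ stay in a compact set, so $\|\psi^\pm-\psi_0\|_k\lesssim\Lambda^{-\theta k}$. Thus $(g_\Lambda,V,\psi^\pm)$ lie in the given open set for large $\Lambda$. At $t=t_0+t_\Lambda$ the triangle inequality gives, for at least one sign,
$$\|\cU_{g_\Lambda,V}(t,0)\psi^\pm\|_{1/j}\gtrsim\Lambda^{\frac1{j(d+1)}-2\theta k}\gtrsim t^{c/j}\,\Lambda^{c/j-2\theta k}\,.$$
The last factor tends to infinity, so $\mathcal G_j$ is dense.

Let $(g,V,\psi)\in\bigcap_j\mathcal G_j$, and let $t_j>j$ be the corresponding times. Then $\psi\neq0$. By interpolation and conservation of the $L^2$ norm,
$$\|\cU_{g,V}(t_j,0)\psi\|_\sigma\geq t_j^{c\sigma}\|\psi\|\qquad\forall\sigma\geq1/j\,,$$
which implies \eqref{growth}. Finally, by the Kuratowski--Ulam theorem, the section of $\bigcap_j\mathcal G_j$ over $g$ is residual for a residual set of $g$.
\end{proof}

\appendix

\section{Perturbation of closed geodesics}\label{app.geo}

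Let $\gamma$ be a primitive closed geodesic, parametrized by arc length $\tau$. It has finitely many self-intersections. By an \emph{arc} we mean a compact interval $I$ such that $\gamma(I)$ contains none of them. Near $\gamma(I)$ we use Fermi coordinates $(\tau,y)$, $y\in\R^\nu$.

We take a Poincar\'e section at $\tau=0\notin I$, with Darboux coordinates $z\in\R^{2\nu}$ centered at $\gamma$, and denote the Poincar\'e map by $\cP$. The normal Jacobi field corresponding to the tangent vector $z$ is denoted by $y_z(\tau)$. It solves $y''+K(\tau)y=0$, where $K$ is the symmetric curvature matrix.

\begin{definition}
An arc $I$ is \emph{$N$-general} if the functions $z\mapsto P(y_z(\tau))$, with $\tau\in I$ and $P$ a polynomial of degree at most $N$, span all polynomials in $z$ of degree at most $N$. The geodesic is $N$-general if it has such an arc.
\end{definition}

This is an open condition on $K|_I$, and it does not depend on the section. The next two lemmas are the version of the method of \cite{KT,CMi} that we need.

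\begin{lemma}\label{general}
If $d=2$ every arc is $N$-general. For any $d$, an arc can be made $N$-general by an arbitrarily small perturbation of the metric which keeps $\gamma$ a geodesic.
\end{lemma}

\begin{proof}
Fix a unit vector $e\in\R^\nu$. Let $v_\tau\in\R^{2\nu}$ correspond to the Jacobi field with $y(\tau)=0$, $y'(\tau)=e$. By conservation of the Wronskian, $e\cdot y_z(\tau)$ is, up to sign, the symplectic product of $z$ and $v_\tau$. The $j$-th powers of these linear forms span the forms of degree $j$ if and only if no nonzero form of degree $j$ vanishes at all the $v_\tau$. It suffices to arrange this for $j=N$. If $d=2$ it holds automatically, since for $\tau$ in a short interval the $v_\tau$ are pairwise non-proportional.

In general we choose $\tau_1<\tau_2<\dots$ in $I$ inductively. Suppose a nonzero form $P$ of degree $N$ vanishes at $v_{\tau_1},\dots,v_{\tau_i}$. Pick $\tau_{i+1}>\tau_i$, let $y$ be the Jacobi field of $v_{\tau_{i+1}}$, and let $I'\subset(\tau_i,\tau_{i+1})$ be a compact interval where $y\neq0$. Take $v$ close to $v_{\tau_{i+1}}$ with $P(v)\neq0$. Using a cutoff, construct $\tilde y$ close to $y$, equal to $y_v$ before $I'$ and to $y$ after $I'$.

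Since $\tilde y\neq0$ on $I'$, we have $\tilde y''+\tilde K\tilde y=0$ for a symmetric $\tilde K$ close to $K$ and equal to it outside $I'$. This curvature is realized by the metric $e^{2w}g$, where $w=-\frac12(\tilde K-K)y\cdot y$ near $\gamma(I')$. The vectors $v_{\tau_1},\dots,v_{\tau_i}$ do not change, while $v_{\tau_{i+1}}$ becomes $v$. The dimension of the space of forms vanishing at all the chosen vectors has dropped, so the process ends after finitely many steps.
\end{proof}

\begin{lemma}\label{jets}
Let $I$ be $N$-general. There are functions $w_1,\dots,w_m$ supported near $\gamma(I)$ with the following property. For $p\in\R^m$ let $\cP_p$ be the Poincar\'e map of $e^{2\sum p_iw_i}g$. Then the map sending $p$ to the $(N-1)$-jet of $\cP_p$ at $0$ is a local diffeomorphism, at $p=0$, into the manifold of $(N-1)$-jets of symplectic maps, not necessarily fixing $0$. The jets which fix $0$ are obtained from metrics for which $\gamma$ is still a geodesic, of the same length.
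\end{lemma}

\begin{proof}
The tangent space to the manifold of jets consists of the Hamiltonian vector fields of polynomials of degree at most $N$ without constant term. The first variation of $\cP_0^{-1}\circ\cP_p$ in the direction $w$ has Hamiltonian $-\int w$, integrated along the geodesic issuing from $z$ until its return. Take $w=\vartheta(\tau)P(y)$ near $\gamma(I)$, with $\vartheta$ supported inside $I$ and $P$ homogeneous of degree $j$. The integral is then
\begin{equation}\label{xray}
\int\vartheta(\tau)P(y_z(\tau))\,d\tau+O(|z|^{j+1})\,.
\end{equation}
For each $1\leq j\leq N$ we can choose such functions whose leading terms form a basis of the forms of degree $j$. The differential is then triangular and invertible. The same argument applies to the functions with $j\geq2$ and the jets fixing $0$. These functions vanish to second order on $\gamma$, which proves the last claim.
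\end{proof}

Suppose that $\gamma$ is $N$-general, and that $A=D\cP(0)$ satisfies $A^q=1$ for a prime $q$ and does not have the eigenvalue $1$. Call $z_0$ \emph{good} if, on some $N$-general arc, the fields $y_{z_0}-y_{A^iz_0}$, $0<i<q$, have no zeros.

Almost every $z_0$ is good. Indeed the matrices $1-A^i$ are invertible. If $\nu\geq2$, the Jacobi fields with a zero on a given arc depend on $\nu+1<2\nu$ parameters. If $\nu=1$, every $z_0\neq0$ is good, since zeros are isolated and every arc is $N$-general.

\begin{lemma}\label{closing}
Let $l\geq2$, and let $g_\rho$, $\rho\geq0$, be a smooth family of metrics with a common closed geodesic $\gamma$. Assume that for $\rho=0$ we are in the situation just described, and let $z_0$ be good. Assume that $\cP_\rho=G_\rho+O(|z|^{N+l})$ for a smooth family of symplectic maps with $G_\rho^q(\rho z_0)=\rho z_0$.

Then for small $\rho>0$ there is a smooth metric, $O(\rho)$-close to $g_0$ in $C^l$, with an $N$-general primitive closed geodesic whose Poincar\'e map has the same $(N-1)$-jet as $G_\rho^q$ at $\rho z_0$.
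\end{lemma}

\begin{proof}
Let $I$ be the arc in the definition of a good vector. Take the functions $w_i$ of Lemma \ref{jets} for $g_0$ and $I$, and let $\cP_{\rho,p}$ be the Poincar\'e map of $e^{2\sum p_iw_i}g_\rho$. The $(N-1)$-jets of $\cP_\rho^q$ and $G_\rho^q$ at $\rho z_0$ differ by $O(\rho^{l+1})$. By Lemma \ref{jets} and the inverse function theorem with parameter $\rho$, there is $p=O(\rho^{l+1})$ such that $\cP_\rho^{q-1}\circ\cP_{\rho,p}$ and $G_\rho^q$ have the same $(N-1)$-jet at $\rho z_0$.

The corresponding orbit passes over $I$ along the $q$ curves
$$y=\rho\,y_{A^iz_0}(\tau)+O(\rho^2)\,,\qquad0\leq i<q\,.$$
The first is at distance $\gtrsim\rho$ from the others. Multiply $\sum p_iw_i$ by a cutoff at scale $\rho$, equal to one near the first curve and to zero near the others. The resulting function $w$ is $O(\rho)$ in $C^l$. For the metric $e^{2w}g_\rho$, the $q$-th return map near $\rho z_0$ is exactly $\cP_\rho^{q-1}\circ\cP_{\rho,p}$.

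So the orbit is closed and has the required jet. It is primitive, and the first curve is an arc, since this curve is disjoint from the rest of the geodesic. This arc is $N$-general because $l\geq2$ and the condition is open.
\end{proof}

\begin{proposition}\label{flat}
For every $N\geq2$, the metrics having an $N$-general primitive closed geodesic with $\cP(z)=z+O(|z|^N)$ are dense in $\cE$.
\end{proposition}

\begin{proof}
Fix $l\geq2$. Starting from a metric in $\cE$, we make finitely many smooth perturbations, each arbitrarily small in $C^l$. By Lemma \ref{general} we may assume that the elliptic geodesic is primitive and $(N+2l)$-general.

By Lemma \ref{jets} we can make $D\cP(0)$ a product of rotations by angles $2\pi\omega_j$, where $\omega\in q^{-1}\Z^\nu$, $q$ is a large prime, and $m\cdot\omega\notin\Z$ for all $m\in\Z^\nu$ with $0<|m|\leq N+2l$. By Birkhoff's theorem, in suitable Darboux coordinates $\cP$ agrees up to $O(|z|^{N+2l})$ with the time one map of a polynomial $h(\cI)=2\pi\omega\cdot\cI+O(|\cI|^2)$ in the actions $\cI_j=(x_j^2+\xi_j^2)/2$. After another application of Lemma \ref{jets} we may assume that $h''(0)$ is invertible.

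Choose a good $z_0$ whose actions are all nonzero. Let $\cI_\rho$ be the actions of $\rho z_0$, and let $G_\rho$ be the time one map of
$$h_\rho(\cI)=h(\cI)-\big(\nabla h(\cI_\rho)-2\pi\omega\big)\cdot\cI\,.$$
Lemma \ref{jets} gives a smooth family of metrics with $\cP_\rho=G_\rho+O(|z|^{N+2l})$. The map $G_\rho^q$ is the time one map of $q(h_\rho-2\pi\omega\cdot\cI)$. As a function of the actions, this Hamiltonian has a nondegenerate critical point at $\cI_\rho$. In particular $G_\rho^q$ fixes $\rho z_0$.

Apply the Morse lemma in the actions and complete the new actions to Darboux coordinates centered at $\rho z_0$. Up to a constant the Hamiltonian becomes $\frac12\sum\pm\xi_j^2$. By Lemma \ref{closing} we obtain an $(N+l)$-general closed geodesic whose Poincar\'e map agrees with the time one map of this Hamiltonian up to $O(|z|^{N+l})$.

Using Lemma \ref{jets}, replace this jet by that of the time one map $A$ of
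$$\tfrac12\sum\pm\big(\xi_j^2+(2\pi/q')^2x_j^2\big)\,,$$
where $q'$ is a large prime. The map $A$ is linear, $A^{q'}=1$, and $1$ is not an eigenvalue. Lemma \ref{closing}, applied to the constant family $G_\rho=A$, gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
\emph{Item 1.} It is enough to show that a metric $g$ close to a flat one lies in $\overline\cE$. By the KAM theorem for smooth Hamiltonians \cite{Sal}, its geodesic flow has a smooth invariant Lagrangian graph on which it is smoothly conjugate to a Diophantine linear flow. Thus, in suitable coordinates on $\T^d$, there is a closed $1$-form $\mu$ of unit length whose dual vector field is a constant vector $\omega$ with dense orbits. The form $\mu$ is invariant under this field, so it is constant.

Choose $\omega'$ close to $\omega$, with rational direction and $\mu(\omega')=1$. Define $g'$ by requiring that $g'=g$ on $\ker\mu$ and $g'(\omega',\cdot)=\mu$. Then $g'$ is close to $g$. In linear coordinates around a closed orbit of $\omega'$, of period $t_*$, we have $g'=d\tau^2+\mathsf h(\tau,x)dx\cdot dx$.

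Multiply $g'$ by a function equal to $1-\varepsilon\,\mathsf Bx\cdot x$ near $x=0$, with $\mathsf B>0$. The linearized equations along $x=0$ are $\dot x=\mathsf h^{-1}\xi$, $\dot\xi=-\varepsilon\mathsf Bx$. In the variables $(x,\xi/\sqrt\varepsilon)$ the monodromy is
$$1+\sqrt\varepsilon\begin{pmatrix}0&\mathsf A\\-t_*\mathsf B&0\end{pmatrix}+O(\varepsilon)\,,\qquad\mathsf A=\int_0^{t_*}\mathsf h(\tau,0)^{-1}d\tau>0\,.$$
Choose $\mathsf B$ so that $t_*\mathsf{AB}$ has distinct eigenvalues $\kappa_j^2>0$. The multipliers are then $1\pm\im\sqrt\varepsilon\kappa_j+O(\varepsilon)$. They are distinct, and each is fixed by inversion in the unit circle, which is a symmetry of the spectrum. So the new metric is in $\cE$ for small $\varepsilon>0$.

\emph{Item 2.} By \cite[Theorem A]{CM}, on a closed surface there is a $C^2$ open and dense set of smooth metrics, each of which either has an Anosov geodesic flow or has a closed geodesic with multipliers on the unit circle. In the second case the metric is in $\overline\cE$, by Lemmas \ref{general} and \ref{jets} with $N=2$. The sphere and the torus carry no Anosov geodesic flow.
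\end{proof}

The last computation in the proof of Item 1, applied to a product metric near a small embedded circle, also shows that $\cE\neq\emptyset$ on every $M$.

\section{Proof of Theorem \ref{nf}}\label{app.nf}

\emph{The metrics.} Take $g_0\in\cO$ and $\gamma$ from Proposition \ref{flat}, and rescale so that $\gamma$ has length $2\pi$. Choose $\gamma(0)$ outside the $N$-general arc and different from the self-intersections. On the section $\{\tau=0\}$ of the unit cotangent bundle we use the Fermi coordinates and their momenta, and call them $(x,\xi)$. The Liouville form restricts to $\xi\,dx$ there.

Let $G_\rho$ be the time $2\pi$ map of $a(x_1)\xi_1$. Since $G_0$ is the identity, Lemma \ref{jets} gives a smooth family $g_\rho\in\cO$ for which $\gamma$ is a geodesic of length $2\pi$ and $\cP_\rho=G_\rho+O(|z|^N)$. All the constructions below depend smoothly on $\rho\in[0,\rho_0]$, which we often omit.

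\emph{The canonical transformation.} Let $p$ be the norm of covectors for $g_\rho$, and let $p_0=\lambda+a(x_1)\xi_1$, the Weyl symbol of $L$. We work first with $\tau\in\R$. On the section $\{\tau=0,\ p_0=1\}$ the Liouville form is also $\xi\,dx$. Identify the two sections, and extend the identification by the flows of $p_0$ and $p$ and by homogeneity. This defines a homogeneous canonical map $\tilde\chi$ near $\gamma_0\cap\{-1<\tau<2\pi+1\}$, with $p\circ\tilde\chi=p_0$.

Let $\mathsf T$ be the translation $\tau\mapsto\tau+2\pi$, and define $\Psi$ near $\tau=0$ by $\tilde\chi\circ\mathsf T=\tilde\chi\circ\Psi$. The map $\Psi$ is homogeneous, canonical and preserves $p_0$, so it extends along the flow. It fixes $\gamma_0$ pointwise, because $\gamma$ has length $2\pi$. On the space of orbits in $\{p_0=1\}$, identified with the section, it induces $\Psi_0=\cP_\rho\circ G_\rho^{-1}={\rm id}+O(|z|^N)$.

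The isotopy $t^{-1}\Psi_0(tz)$, $0\leq t\leq1$, is generated by Hamiltonians which are $O(|z|^{N+1})$. Extend them to functions homogeneous of degree one and invariant under the flow of $p_0$. Their time one map is $\Psi$. Indeed the two maps preserve $p_0$ and the Liouville form and induce the same map on orbits. So they differ by the flow of $p_0$ for a constant time, and this time is zero on $\gamma_0$.

The map $\mathsf T\Psi^{-1}\mathsf T^{-1}$ is therefore generated by Hamiltonians of the same kind. Multiply them by a cutoff in $\tau$. We obtain a homogeneous canonical map $\Theta$, equal to the identity for $\tau\leq2$ and to $\mathsf T\Psi^{-1}\mathsf T^{-1}$ for $\tau\geq4$, with $p_0\circ\Theta=p_0+O(\lambda|z|^{N+1})$. Then $\chi=\tilde\chi\circ\Theta$ satisfies $\chi\circ\mathsf T=\chi$ near $\tau=0$, so it is defined near $\gamma_0$ in $T^*Y$. It is injective there because $\gamma$ is primitive, and
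\begin{equation}\label{princ}
p\circ\chi=p_0+O(\lambda|z|^{N+1})\,.
\end{equation}

In Fermi coordinates $\Phi_\rho(0,x)=(0,x)$, and $\Phi_\rho(\tau,0)=\gamma(\tau)$. This proves Item 4. Over the $N$-general arc, the point $\pi_M\chi_0(\tau,x,1,\xi)$ has Fermi coordinates $(\tau+O(|z|),\,y_z(\tau)+O(|z|^2))$. The integrals in Item 3 thus have the form \eqref{xray}, and we obtain the $W_\beta$ by solving a triangular linear system.

\emph{Quantization.} We follow the standard construction, as in \cite{Wei,Gui}. The Maslov bundle of the graph of $\chi$ is flat, and this graph retracts to a circle. Choose $\alpha$ so as to cancel its holonomy. There is then a classical Fourier integral operator $F:L^2_\alpha(Y)\to L^2(M)$ associated with $\chi$ whose principal symbol near $\gamma_0$ is a parallel section of modulus one times the symplectic half-density. Multiplying by a microlocal $(F^*F)^{-1/2}$ makes $F$ microlocally unitary without changing this symbol. This gives Item 1.

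The operator $A=F^*(-\Delta_{g_\rho})F$ has principal symbol $p^2\circ\chi$. Apply the transport formula \cite[Theorem 5.3.1]{DH} to the kernel of the microlocal identity $-\Delta_{g_\rho}F=FA$. It says that the difference of the two subprincipal symbols, multiplied by the symbol of $F$, is a constant multiple of the Lie derivative of that symbol along the Hamiltonian flow. This derivative vanishes, and so does the subprincipal symbol of the Laplacian on half-densities. Hence $A$ has zero subprincipal symbol. The same is true of $L^2$. By \eqref{princ}, the Weyl symbol of $A-L^2$ has the form
$$O(\lambda^2|z|^{N+1})+b_0+b_1+\dots\,,$$
where $b_j$ is real and homogeneous of degree $-j$.

\emph{Averaging.} Replace $F$ by $Fe^{\im\Op(f_j)}$, where $f_j$ is real and homogeneous of degree $-1-j$ near $\gamma_0$. The components of degree greater than $-j$ do not change, while $b_j$ becomes $b_j+2p_0\{p_0,f_j\}$ up to $O(\lambda^{-j}|z|^N)$. Now
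$$\{p_0,\cdot\}=\partial_\tau+\{a\xi_1,\cdot\}\,,$$
and the second operator raises the order of vanishing at $z=0$, because $r\geq2$. So we can determine the Taylor coefficients of $f_j$ in $z$ one degree at a time, by integrating periodic functions of zero mean, in such a way that $b_j/(2p_0)+\{p_0,f_j\}$ is independent of $\tau$ up to order $N$ in $z$. Since $p_0$ does not depend on $\tau$, the same is true of the new $b_j$.

Doing this for $j=0,\dots,N-1$ gives Item 2 and preserves the other items. \qed

\end{document}
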